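\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheoremstyle{quoted}{}{}{\itshape}{}{\bfseries}{}{.5em}{#1 \thmnote{#3}.}
\theoremstyle{quoted}
\newtheorem*{mainthm}{Theorem}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Inn}{\operatorname{Inn}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\PF}{\operatorname{PF}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\vto}{\dashrightarrow}
\newcommand{\sm}{\smallsetminus}

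\title[Faithful outer actions of $\Out(F_n)$ on RAAGs]{Faithful outer actions of $\Out(F_n)$ on right-angled Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $n\geqslant 7$ we find all RAAGs on which some finite index subgroup of $\Out(F_n)$ acts faithfully by outer automorphisms. The defining graph must be the join of a discrete graph on $d(n-1)+1$ vertices with another graph, and the action on the corresponding free group must come from a finite cover. The size of the graph is unrestricted.

We also prove that $\Aut(F_n)$ virtually embeds into $\Aut(A_\Gamma)$ exactly when $\Gamma$ has $n$ vertices with equal links, and that $\Out(F_n)$ never does.
\end{abstract}

\maketitle

\section{Introduction}

We ask on which right-angled Artin groups (RAAGs) $A_\Gamma$ the group $\Out(F_n)$, or one of its finite index subgroups, can act faithfully by outer automorphisms.

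If $\Gamma$ is complete then $\Out(A_\Gamma)$ is linear, and for $n\geqslant 4$ there is no such action by Formanek--Procesi~\cite{FP}. If $\Gamma$ is discrete we are looking for embeddings into $\Out(F_m)$. Bridson--Vogtmann \cite[Question 20]{BV1} asked for which $m$ the group $\Out(F_n)$ admits one, and whether it does for all large $m$. Examples with $m$ exponential in $n$ are due to Bogopolski--Puga~\cite{BP} and Bridson--Vogtmann~\cite{BV2}. Obstructions for $m$ up to a quadratic function of $n$ were found in \cite{BV2,K1,BKP}, and Farb--Handel~\cite{FH} classified embeddings of finite index subgroups when $m=n$. For general $\Gamma$, Kielak~\cite{K2} determined when the index two subgroup of $\Out(F_n)$ acts non-trivially, assuming that $\Gamma$ has fewer than $\frac12\binom n2$ vertices. The arguments of \cite{BV2,K1,K2,BKP} rest on finite subgroups, and do not apply to large graphs or to torsion-free subgroups of finite index.

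\smallskip
Faithful actions can be built from covers. Say that an outer action $\phi$ of a finite index subgroup of $\Out(F_n)$ on $F_m$ is \emph{induced by a cover} if $F_m$ can be identified with a finite index subgroup of $F_n$ so that, for all $\gamma$ in a further finite index subgroup, $\phi(\gamma)$ is represented by the restriction of a representative of $\gamma$. This forces
\[ m=d(n-1)+1 \]
where $d$ is the index, and faithful actions of this kind exist for every $d\geqslant1$ \cite[Proposition 2.5]{BV2}. They extend to $F_m\times A_\Sigma$ for any graph $\Sigma$. Our main result is that every faithful action contains one of these.

\begin{mainthm}[\ref{main out}]
Let $n\geqslant7$, let $\Gamma$ be any finite simplicial graph, and let $\phi$ be an embedding of a finite index subgroup of $\Out(F_n)$ into $\Out(A_\Gamma)$. Then $\Gamma$ is the join of a discrete graph $\Theta$ and a (possibly empty) graph, and the action on the free group $A_\Theta$ is induced by a cover.

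Thus $\Out(F_n)$ virtually embeds into $\Out(A_\Gamma)$ if and only if $\Gamma$ is such a join with $|\Theta|=d(n-1)+1$ for some $d\geqslant1$.
\end{mainthm}

In particular $\Out(F_n)$ does not embed into $\Out(F_m)$ unless $n-1$ divides $m-1$.

Wade~\cite{W1} proved that, for $n\geqslant3$, there is a homomorphism $\SL_n(\Z)\to\Out(A_\Gamma)$ with infinite image exactly when $\Gamma$ has $n$ vertices with equal stars. Vertices with equal \emph{links} instead give a copy of $\Aut(F_n)$, and we prove the matching statement.

\begin{mainthm}[\ref{main aut}]
Let $n\geqslant7$. A finite index subgroup of $\Aut(F_n)$ embeds into $\Aut(A_\Gamma)$ if and only if $\Gamma$ has $n$ vertices with equal links.
\end{mainthm}

Both theorems use much less than injectivity. For a basis $x_1,\dots,x_n$, the automorphisms $x_n\mapsto x_nw$ with $w\in\langle x_1,x_2\rangle$ form a free group, and we only need the image of one such group to satisfy no law. We do not classify the remaining homomorphisms, which include all linear representations. In particular we do not decide whether those with target $\Out(F_m)$ have finite image.

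\smallskip
As in~\cite{K2}, the proof is an induction over invariant subgraphs. Its difficult case is that of a disconnected graph, that is of a free product. We first replace the factors by finite quotients, and prove the following (the terms are defined in Section~\ref{sec tools}).

\begin{mainthm}[\ref{virtually free}]
Let $n\geqslant7$, and let a finite index subgroup of $\Aut(F_n)$ act by outer automorphisms on a finitely generated free product $V$ of finite and free groups. Then either all twisting groups of rank at most $n-3$ have finite image, or some free factor of $V$ is equivariantly isomorphic to a finite index subgroup of $F_n$. If the action factors through $\Out(F_n)$, the free factor can be taken to be $V$.
\end{mainthm}

To prove this we show that twisting groups act by twisting the edges of a free splitting. The twisting elements define homomorphisms from finite index subgroups of free factors of $F_n$ to $V$, and we glue these together. In Section~\ref{sec products} we return from finite factors to RAAGs, using train tracks and a variant of the argument of Formanek--Procesi. The last section gives two applications.

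\section{The tools}\label{sec tools}

\subsection{Automorphisms of free groups}

Throughout, $F$ is a finitely generated non-abelian free group, and $\ad_g$ is the map $x\mapsto gxg^{-1}$.

A \emph{virtual homomorphism} $G\vto G'$ is a homomorphism defined on a finite index subgroup of $G$. Two are identified if they agree on a finite index subgroup. If roots are unique in $G'$, as they are in RAAGs, then two representatives agree wherever both are defined. A virtual homomorphism to $F$ is \emph{non-abelian} if its image is; this does not depend on the representative. A \emph{lift} of $u\colon\Delta\vto\Out(G)$ is a virtual homomorphism $\Delta\vto\Aut(G)$ inducing $u$.

\begin{dfn}[Twisting maps]
Let $F_n=D*F(Y)$ and $e\in Y^{\pm1}$. The \emph{twisting map} $\rho_e\colon D\to\Aut(F_n)$ is the homomorphism for which $\rho_e(d)$ sends $e$ to $ed$, and fixes $D$ and $Y\sm\{e^{\pm1}\}$ pointwise. Its image is a \emph{twisting group}.
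\end{dfn}

We embed $\Aut(D)$ into $\Aut(F_n)$ by letting it fix $Y$. The images of distinct $\rho_e$ commute, and $\gamma\rho_e(d)\gamma^{-1}=\rho_e(\gamma d)$ for $\gamma\in\Aut(D)$. If $e'\neq e^{\pm1}$ and $\theta$ is the Nielsen automorphism $e'\mapsto e'e^{-1}$, then
\begin{equation}\label{poison}
\theta\rho_e(d)\theta^{-1}=\rho_e(d)\rho_{e'}(d)
\end{equation}
This is the relation exploited in~\cite{FP}. If $D$ is cyclic then
\begin{equation}\label{inner}
\prod_{e\in Y^{\pm1}}\rho_e(d)=\ad_d^{-1}
\end{equation}

\begin{dfn}[Essential homomorphisms]
A virtual homomorphism $\phi$ with domain $\Aut(F_n)$ is \emph{inessential} if, for every twisting map $\rho$ defined on a free factor of rank two, the image of $\phi\rho$ satisfies a (non-trivial) law. Otherwise $\phi$ is \emph{essential}.
\end{dfn}

We view virtual homomorphisms from $\Out(F_n)$ as defined on $\Aut(F_n)$. Virtual embeddings of either group are essential. Note that the class of groups satisfying a law contains the finite groups, and is closed under subgroups, quotients and extensions.

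\begin{thm}[Bestvina--Feighn--Handel]\label{bfh}
\leavevmode
\begin{enumerate}
\item \cite[Sections 3.1 and 3.3]{BFH2} Each $\psi\in\Out(F)$ has a set $\mathcal L(\psi)$ of attracting laminations, whose cardinality is bounded in terms of $F$. It is unchanged by taking positive powers, and is empty if and only if $\psi$ is polynomially growing. The stabiliser of an attracting lamination $\Lambda$ carries a homomorphism $\PF_\Lambda$ to $\R$, with $\PF_\Lambda(\psi)>0$ if and only if $\Lambda\in\mathcal L(\psi)$. Both constructions are natural under conjugation.
\item \cite{BFH4} A finitely generated subgroup of $\Out(F)$ consisting of polynomially growing elements virtually preserves a non-trivial free splitting of $F$.
\item \cite{BFH2,BFH3,BFH4} A subgroup of $\Out(F)$ satisfying a law is finitely generated and virtually abelian.
\item \cite[Proposition 2.4]{BFH1} The attracting lamination of a fully irreducible automorphism is carried by no finitely generated subgroup of infinite index.
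\end{enumerate}
\end{thm}

\begin{cor}\label{no invariant}
Let $n\geqslant3$. A non-trivial finitely generated subgroup of $F_n$ whose conjugacy class has finite $\Out(F_n)$-orbit is of finite index.
\end{cor}
\begin{proof}
The class is fixed by an atoroidal fully irreducible automorphism. Iterating this automorphism on a non-trivial element shows that the subgroup carries its attracting lamination.
\end{proof}

\begin{thm}[\cite{KKN,KNO,Ni}]\label{T}
For $r\geqslant4$ the group $\Aut(F_r)$ has property $(T)$. Hence each of its finite index subgroups has no non-zero homomorphism to $\R$, and fixes a point whenever it acts on a tree.
\end{thm}

The case $r=4$ is taken from the preprint~\cite{Ni}; it is needed only when $n=7$.

\begin{lem}\label{characters}
Let $A$ be free of finite rank at least $4$. If $\chi\colon A\vto\R$ is invariant under a finite index subgroup $H$ of $\Aut(A)$, then $\chi=0$.
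\end{lem}
\begin{proof}
We use the determinant of the Magnus representation (compare Morita~\cite{Mo}). Let $\chi$ be defined on a characteristic subgroup $K$ with basis $y_1,\dots,y_r$. For $\alpha\in\Aut(K)$, the determinant of the abelianised Fox Jacobian is a unit of $\Z[H_1(K)]$, and so is equal up to sign to some $\delta(\alpha)\in H_1(K)$. By the chain rule $\delta$ is a crossed homomorphism. The Jacobian of $\ad_a$ is the sum of $aI$ and the rank one matrix $\big((1-y_i)\,\partial a/\partial y_j\big)$, which has trace $1-a$. Thus $\delta(\ad_a)=(r-1)[a]$. Now $\chi\circ\delta$ is a homomorphism on $H$, and vanishes by Theorem~\ref{T}. Evaluating it on inner automorphisms gives $\chi=0$.
\end{proof}

\begin{lem}\label{FA}
Let $A$ be as above. Every action of a finite index subgroup $H$ of $A^k\rtimes\Aut(A)$ on a tree fixes a point.
\end{lem}
\begin{proof}
Let $A_i$ be the intersection of $H$ with the $i$-th copy of $A$. Suppose that $A_i$ fixes no point. It then has a unique minimal subtree $Z$, which is $H$-invariant. If $Z$ is a line, translation along it contradicts Lemma~\ref{characters}. Otherwise the centraliser of $A_i$ acts trivially on $Z$. The kernel of the epimorphism
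\[ A\rtimes\Aut(A)\to\Aut(A),\qquad (a,\gamma)\mapsto\ad_a\gamma \]
centralises $A$. So a finite index subgroup of $\Aut(A)$ acts on $Z$ without a fixed point, contradicting Theorem~\ref{T}.

The commuting groups $A_i$ therefore have a common fixed subtree, in which $H\cap\Aut(A)$ fixes a point. This point has finite $H$-orbit.
\end{proof}

\subsection{Linear representations}

The next lemma is a finitary version of the argument of Formanek--Procesi~\cite{FP}.

\begin{lem}\label{index}
Let $c_0,c_1,\dots$ and $f_1,f_2,\dots$ be homomorphisms from a group to $\GL_d(\C)$. Suppose that for every $j\geqslant1$ the images of $f_j$ and $c_j$ commute, and that $c_{j-1}$ is the pointwise product $f_jc_j$. Then all but at most $d^3$ of the $f_j$ have virtually solvable image.
\end{lem}
\begin{proof}
Fix $J$, and take the Zariski closure of the image of $(c_0,\dots,c_J,f_1,\dots,f_J)$. We may assume that its Lie algebra has a non-zero Levi subalgebra. In the latter choose an $\mathfrak{sl}_2$-triple $(e,h,e')$ projecting non-trivially to every simple factor. For each of our homomorphisms $\pi$ put $t(\pi)=\tr\big(\pi_*(h)^2\big)$. This is an integer between $0$ and $d^3$, and it is positive unless the image of $\pi$ is virtually solvable. Since $h=[e,e']$ and $f_j$ commutes with $c_j$, we have $\tr\big(f_{j*}(h)c_{j*}(h)\big)=0$. Hence $t(c_{j-1})=t(f_j)+t(c_j)$, and so $\sum_{j\leqslant J}t(f_j)\leqslant d^3$.
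\end{proof}

\begin{cor}[\cite{FP}]\label{linear}
For $n\geqslant4$, every $\Aut(F_n)\vto\GL_d(\C)$ is inessential.
\end{cor}
\begin{proof}
Induce to a representation of $\Aut(F_n)$. By \eqref{poison}, Lemma~\ref{index} applies to its compositions with $c_j=\theta^{-j}\rho_e\theta^j$ and $f_j=\theta^{-j}\rho_{e'}\theta^j$. The $f_j$ are all conjugate to $\rho_{e'}$.
\end{proof}

We say that a virtual rational representation of $\Aut(F_n)$ \emph{involves} $\Q^n$ if $H_1(F_n;\Q)$ is a composition factor of its restriction to some finite index subgroup. Since $H_1(F_n;\Q)$ is irreducible for all such subgroups, an extension of two representations involves $\Q^n$ if and only if one of the two does.

\subsection{Equivariant maps to free groups}

We start with a form of the `big powers' argument.

\begin{lem}\label{words}
Let $C$ be finitely generated, and let $f_1,\dots,f_k\colon C\vto F$. Suppose that $\prod f_i(u)^{m_i}=1$ for all $u$ in the commutator subgroup of some finite index subgroup of $C$. Delete from the word $\prod f_i^{m_i}$ the letters which are not non-abelian. Then the resulting word is trivial in the free group on the set of virtual homomorphisms $C\vto F$.
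\end{lem}
\begin{proof}
Embed $F$ into $\SL_2(\C)$. After shrinking $C$, all $f_i$ are defined on $C$, and the image of $C$ in $\SL_2(\C)^k$ has connected Zariski closure. The same is then true of $M=[C,C]$. The deleted letters are precisely those vanishing on $M$.

Let $f_i,f_j$ be non-abelian, and suppose that $f_i(u)$ and $f_j(u)$ commute for all $u\in M$. Pick $u\in M$ for which both are non-trivial. For $c\in C$, the images of $cuc^{-1}$ under $f_i$ and $f_j$ have a common axis $\ell_c$ in a Cayley tree of $F$, and $f_i(c')\ell_c=\ell_{c'c}=f_j(c')\ell_c$. There are at least two distinct lines $\ell_c$, and only the identity preserves two distinct lines. Hence $f_i=f_j$.

A connected algebraic group is not a finite union of proper closed subsets. So there is $u\in M$ at which the distinct non-abelian letters take non-trivial, pairwise non-commuting values. High powers of these values freely generate a free group, and we apply the hypothesis to a high power of $u$.
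\end{proof}

\begin{dfn}[Equivariant maps]
Given $\psi\colon\Aut(A)\vto\Out(G)$, we call $f\colon A\vto G$ \emph{equivariant} if for every $\gamma$ in some finite index subgroup of $\Aut(A)$ there is a representative $\alpha$ of $\psi(\gamma)$ with $f\circ\gamma=\alpha\circ f$.
\end{dfn}

\begin{prop}\label{germs}
Let $A$ be free of finite rank at least $5$, and fix $\psi\colon\Aut(A)\vto\Out(F)$. An equivariant $f\colon A\vto F$ is either trivial on every proper free factor, or non-abelian on every free factor of rank at least two. Two maps of the second kind which agree on a free factor of rank two are equal.
\end{prop}
\begin{proof}
Let $A=C*\langle x\rangle$. If $f|_C$ has cyclic image then it is trivial, by Lemma~\ref{characters} applied to $C$. Write $f_i=f\circ\ad_{x^i}$, and let $x^N$ lie in the domain of $f$, with $N>0$. For $u$ in a finite index subgroup of $C$ we have
\begin{equation}\label{expand}
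f\big(\rho_x(u)x^N\big)=f_1(u)\cdots f_N(u)\,f(x^N)
\end{equation}

Suppose that $f(x^N)=1$. By equivariance the left-hand side of \eqref{expand} is trivial, so by Lemma~\ref{words} the map $f_N|_C=f|_C$ has cyclic image, and is therefore trivial. Thus if $f$ kills a power of one element of a basis, it is trivial on the factor generated by the others. It then kills powers of all elements of this basis, and of every basis obtained from it by a Nielsen move. Continuing, we see that $f$ is trivial on every proper free factor.

Now let $f,f'$ be equivariant and kill no power of a primitive element. Both are non-abelian on all factors of corank one. We claim that if they agree on powers of two elements $x,b$ of a basis, then $f=f'$.

Let $C\ni b$ be a complement of $x$. For $u$ in a finite index subgroup $C'$ of $C$ write $f\rho_x(u)=\alpha_uf$ and $f'\rho_x(u)=\alpha'_uf'$. The automorphisms $\alpha_u$ and $\alpha'_u$ are uniquely determined representatives of one outer class, so they depend homomorphically on $u$. Both fix $f(b^N)\neq1$, and so they differ by a homomorphism from $C'$ to the cyclic centraliser of this element. They therefore agree for $u\in[C',C']$. By \eqref{expand} and Lemma~\ref{words}, the positive words $f_1\cdots f_N$ and $f'_1\cdots f'_N$ coincide after restriction to $C$. Comparing last letters, and using $f(x^N)=f'(x^N)$, we get $f|_C=f'|_C$.

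Using Nielsen moves as before, $f$ and $f'$ agree on powers of all primitive elements. So for $a$ in their common domain, $f'(a)^{-1}f(a)$ centralises the images of all these powers. These images generate a non-abelian group, and the claim follows.

Finally, if $f$ were abelian on $\langle x,b\rangle$ then the claim would give $f=\ad_{f(b^N)}\circ f$, which is impossible as $f$ is non-abelian.
\end{proof}

\subsection{Free splittings}

A \emph{free splitting} of a finitely generated group $G$ is a minimal simplicial $G$-tree $S$ with trivial edge stabilisers; it is \emph{trivial} if it is a point. We write $G_v$ for the stabiliser of a vertex $v$. If a group of outer automorphisms preserves $S$ and acts trivially on $S/G$, then each edge $\epsilon$ is fixed by a unique lift $s_\epsilon$ of the group.

Suppose that the group also preserves a non-trivial free splitting $S_v$ of a non-cyclic $G_v$, and that $s_\epsilon$ fixes a point of $S_v$ for each edge $\epsilon$ at $v$. Attaching the edges to these points, we \emph{blow up} the orbit of $v$ and obtain a finer invariant free splitting. This strictly decreases the free factor system of vertex groups, and so can be repeated only finitely often.

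The next result is in the spirit of the canonical splittings of Guirardel--Horbez~\cite{GH2}; the point is that here the splitting is free.

\begin{prop}\label{normaliser}
Let $\Delta\unlhd H\leqslant\Out(F)$, where $\Delta$ is finitely generated, consists of polynomially growing elements, and is not virtually abelian. Then $H$ preserves a non-trivial free splitting of $F$.
\end{prop}
\begin{proof}
Call $N\leqslant\Delta$ \emph{ample} if it is characteristic and $\Delta/N$ satisfies a law. By Theorem~\ref{bfh}(3), ample subgroups satisfy no law. If $N_0$ has finite index in an ample $N$, then $[N_0,N_0]$ contains an ample subgroup, namely the commutator subgroup of the group generated by the $k$-th powers in $N$, for suitable $k$.

We first find an ample $N$, a free splitting $S$ preserved by $N$ with trivial action on $S/F$, and an edge $\epsilon$ at a vertex $v$, such that
\begin{itemize}
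\item[$(*)$] $F_v\neq1$, and no non-trivial element of $F_v$ is virtually fixed by $s_\epsilon(N)$.
\end{itemize}
Start with $N=\Delta$ and $S$ trivial. At every stage the conjugacy classes of the vertex groups will be virtually $\Delta$-invariant. Some $F_v$ is non-abelian, since the stabiliser of a free splitting with cyclic vertex groups is virtually abelian. By Theorem~\ref{bfh}(2), $F_v$ has a non-trivial virtually $\Delta$-invariant free splitting $S_v$.

Suppose that for each edge $\epsilon$ at $v$, the group $s_\epsilon(N)$ virtually fixes some non-trivial $c\in F_v$. If $c$ is elliptic in $S_v$, its stabiliser fixes the unique fixed vertex of $c$. If $c$ is hyperbolic, the commutator subgroup of its stabiliser fixes the axis of $c$ pointwise. So after replacing $N$ by a smaller ample subgroup we can blow up $v$. This process terminates, and $(*)$ follows.

\smallskip
Call a non-empty proper clopen subset of $\partial F$ a \emph{half-space}. Two half-spaces \emph{cross} if they divide $\partial F$ into four non-empty parts. A half-space is a union of shadows of components of the complement of a finite subtree of a Cayley tree. Hence it has trivial stabiliser in $F$, only finitely many of its translates cross a given half-space, and only finitely many lie between two given ones. By Dunwoody's construction~\cite{Du}, finitely many $F$-orbits of pairwise non-crossing half-spaces are the half-spaces of the edges of a non-trivial free splitting. In particular, the number of orbits in any $F$-invariant non-crossing family is bounded in terms of $F$.

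A half-space $W$ is \emph{periodic} if its $F$-orbit is virtually $N$-invariant. It is then preserved by a unique lift $s_W\colon N\vto\Aut(F)$. If periodic half-spaces $W,W'$ cross, then $s_W=s_{W'}$, because $s_W$ permutes the finitely many translates of $W'$ crossing $W$. The family of periodic half-spaces which cross no periodic half-space is invariant under the preimage of $H$ in $\Aut(F)$. So it suffices to show that this family is non-empty.

Let $s=s_\epsilon$. By $(*)$, only finitely many edges at $v$ are virtually fixed by $s$. Removing from $\partial F$ the half-spaces beyond these edges leaves a half-space $W_0\supseteq\partial F_v$, virtually preserved by $s$. Suppose that $g\in F\sm\{1\}$ is virtually fixed by $s$. Then $gv\neq v$, and $s$ virtually fixes the segment from $v$ to $gv$. Hence $gW_0\cap W_0=\emptyset$.

Let $\mathcal B$ be the set of half-spaces contained in $W_0$ and virtually preserved by $s$. Take $W,W'\in\mathcal B$ and $g\neq1$. If $gW$ crossed or equalled $W'$, their lifts would agree, so $s$ would virtually fix $g$, and then $gW$ and $W'$ would be disjoint. So the members of a chain in $\mathcal B$ lie in distinct orbits of a non-crossing family. Thus $\mathcal B$ has a minimal element $W$. If a periodic $W'$ crossed $W$, then $W\cap W'$ would be a smaller element of $\mathcal B$. Hence $W$ is as required.
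\end{proof}

We borrow the following term from Cohen--Lustig~\cite{CL}, who use it for individual Dehn twists. Let $\Delta$ be finitely generated and let $u\colon\Delta\vto\Out(F)$.

\begin{dfn}[Twistors]
A non-abelian $f\colon\Delta\vto F$ is a \emph{twistor} of $u$ if some lift $s$ of $u$ fixes the image of $f$ pointwise, and the lift $s'(\delta)=\ad_{f(\delta)}s(\delta)$ preserves a half-space. The lifts $s,s'$ are determined by $f$. We let $\mathbb T(u)$ be the graph whose edges are the twistors, with $f$ running from the vertex $s$ to the vertex $s'$.

A \emph{twisting tree} for $u$ is a virtually invariant free splitting $T$, together with an $F$-equivariant choice of lifts $s_v$ fixing $v$ and every element of $F_v$, such that for each edge $\epsilon$ at $v$ we have $s_\epsilon(\delta)=\ad_{f(\delta)}s_v(\delta)$ with $f\colon\Delta\vto F_v$ trivial or non-abelian. We call $f$ the \emph{label} of $\epsilon$ at $v$.
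\end{dfn}

\begin{lem}\label{twistors}
If $T$ is a twisting tree for $u$, then the twistors of $u$ are exactly the non-trivial labels of $T$. If there are none then $u$ is trivial; otherwise $\mathbb T(u)$ is a tree.
\end{lem}
\begin{proof}
We modify $T$ without changing its set of non-trivial labels. Subdivide each edge $\epsilon$, giving the midpoint the lift $s_\epsilon$. Collapse all edges with both labels trivial. Each edge now has exactly one non-trivial label, at what we call its initial vertex. Two edges with the same label have the same initial vertex and lie in distinct orbits; fold such pairs until none remain. These moves identify only vertices with equal lifts. By equivariance the common lift fixes the new vertex group pointwise, so we still have a twisting tree. If it is a point then $u$ is trivial. Assume that it is not.

The lift of an edge equals that of its terminal vertex. It differs from the lift of its initial vertex, and from the lifts of all other edges there. Since fixed sets are subtrees, no lift fixes a line, and distinct vertices have distinct lifts. Every non-trivial label is a twistor, so once we prove the converse we will have $T=\mathbb T(u)$.

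Let $f$ be a twistor with image $Q$ and lifts $s,s'$. If $Q$ fixed no vertex, then $s$ would act trivially on the minimal subtree of $Q$, since it centralises $Q$ and this subtree is not a line. So $Q\leqslant F_v$ for some $v$, and $s=s_v$. Let $s'$ preserve a half-space $W$. On $\partial F_v$ the lift $s'$ acts as $Q$ does. As $Q$ acts minimally on $\partial Q$, we may replace $W$ by its complement to arrange $W\cap\partial Q=\emptyset$. Then $W\cap\partial F_v=\emptyset$, since every non-empty closed $Q$-invariant set contains $\partial Q$. By compactness, $W$ meets the half-spaces beyond only finitely many edges at $v$. So $s'$ virtually fixes one of these edges, and $f$ is its label.
\end{proof}

\subsection{Automorphisms of RAAGs}

All subgraphs are induced, and $\lk(\Sigma)$ is the set of vertices adjacent to every vertex of $\Sigma$. Two vertices are \emph{equivalent} if they have equal links or equal stars. The class $[v]$ of a vertex is discrete in the first case and complete in the second.

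Let $\Out^0(A_\Gamma)$ be the finite index subgroup of $\Out(A_\Gamma)$ generated by inversions, partial conjugations and transvections~\cite{La}. A subgraph $\Sigma$ is \emph{invariant} if this group preserves the conjugacy class of $A_\Sigma$. We then have induced outer actions on $A_\Sigma$ and on the quotient $A_{\Gamma\sm\Sigma}$.

\begin{lem}\label{raag facts}
\leavevmode
\begin{enumerate}
\item \emph{(Hensel--Kielak~\cite{HK}; see~\cite{K2}.)} The following are invariant: connected components with at least two vertices; $\lk(\Sigma)$ when $\Sigma$ is not a cone; $\lk(\Sigma)\cup\lk(\lk(\Sigma))$ for any $\Sigma$.
\item \emph{(Charney--Vogtmann \cite[Sections 3 and 4]{CV}.)} If $\Gamma$ is connected, there is a family of classes $[v]$ (the maximal ones) such that $[v]$ and $J_v=[v]\cup\lk([v])$ are invariant, and $\Out^0(A_\Gamma)\to\prod\Out(A_{J_v})$ has abelian kernel.
\item The module $H_1(A_\Gamma;\Q)=\Q^\Gamma$ has an $\Out^0(A_\Gamma)$-invariant filtration by coordinate subspaces whose quotients are the spaces $\Q^{[v]}$.
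\end{enumerate}
\end{lem}

Part (3) is read off from the generators. We also use that RAAGs are linear~\cite{Hu}, hence residually finite, and that the quotient of a RAAG by its centre is a RAAG.

\section{Actions on virtually free groups}

In this section $n\geqslant7$. We fix $\phi\colon\Aut(F_n)\vto\Out(F)$, defined on a normal subgroup $H_0$ of finite index.

\begin{lem}\label{polynomial}
Let $F_n=A*\langle x,y\rangle$. The image under $\phi$ of the product $A^4$ of the four twisting groups $\rho_e(A)$ consists of polynomially growing elements.
\end{lem}
\begin{proof}
Take $e'\neq e^{\pm1}$, and put $u=\phi\rho_e$ and $u'=\phi\rho_{e'}$. The image of $u'$ permutes each set $\mathcal L(u(b))$, and these sets have bounded size. So a single characteristic finite index subgroup $A'\leqslant A$ fixes, via $u'$, every element of $\Omega=\bigcup_b\mathcal L(u(b))$. If $\Lambda\in\Omega$ and $\PF_\Lambda\circ u'\neq0$, then $\Lambda\in\mathcal L(u'(a))$ for some $a$ in a fixed finite symmetric generating set of $A'$. So there are finitely many such $\Lambda$. They are permuted by $H_0\cap\Aut(A)$, and so by Lemma~\ref{characters} there are none.

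The same holds with $u$ and $u'$ exchanged. Hence, for $a$ in a finite index subgroup, $\mathcal L(u(a))$ and $\mathcal L(u'(a))$ are disjoint subsets of $\mathcal L(u(a)u'(a))$. For $\gamma\in\Aut(F_n)$ put
\[ \ell(\gamma)=\sum_{H_0g}\big|\mathcal L\big(\phi(g\gamma^kg^{-1})\big)\big| \]
where $k$ is the index of $H_0$. This is a class function, unchanged by taking positive powers. The above applies to every conjugate of the pair $\rho_e,\rho_{e'}$, and so
\[ \ell\big(\rho_e(a)\rho_{e'}(a)\big)\geqslant\ell\big(\rho_e(a)\big)+\ell\big(\rho_{e'}(a)\big) \]
Now \eqref{poison} gives $\ell(\rho_{e'}(a))=0$.

Finally, an attracting lamination $\Lambda$ of a product of commuting elements is fixed by a power of each of them, and $\PF_\Lambda$ is positive on one of these powers. So a product of commuting polynomially growing elements grows polynomially.
\end{proof}

\begin{lem}\label{twisting tree}
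In the same setting there is a free splitting $T$ of $F$ with the following property. For every proper free factor $D$ of $A$ of rank at least two, $T$ is a twisting tree for $\phi|_{D^4}$. Each non-trivial label is a coordinate projection followed by the restriction of an equivariant map $A\vto F$ of the second kind in Proposition~\ref{germs}. These projections and maps do not depend on $D$.
\end{lem}
\begin{proof}
Let $H=H_0\cap(A^4\rtimes\Aut(A))$ and $\Delta=H\cap A^4$; we freely replace $H$ by finite index subgroups. Choose a virtually $H$-invariant free splitting $T$ whose system of vertex groups is minimal. We may assume that $H$ acts trivially on $T/F$.

Let $F_v$ be non-abelian. If the image of $\Delta$ in $\Out(F_v)$ were not virtually abelian, then Lemma~\ref{polynomial} and Proposition~\ref{normaliser} would give an $H$-invariant free splitting of $F_v$, and Lemma~\ref{FA} would let us blow up $v$. So we may assume that this image is $\Z^r$. By Theorem~\ref{bfh}(3), every element of $H$ acts on $\Z^r$ with finite order, so $H$ acts through a finite group. Lemma~\ref{characters} gives $r=0$.

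Thus for each edge $\epsilon$ at $v$ and $\delta\in\Delta$, the automorphism $s_\epsilon(\delta)$ acts on $F_v$ as $\ad_{f(\delta)}$, for a homomorphism $f\colon\Delta\to F_v$. Let $s_v$ be the lift of $\Delta$ fixing $F_v$ pointwise. We have
\[ f(h\delta h^{-1})=s_\epsilon(h)\big(f(\delta)\big) \]
for $h\in H$, so the restrictions of $f$ to the four factors are equivariant. Their images commute, so at most one is of the second kind. The others are trivial on $D$.

If $F_v$ is cyclic or trivial, we may assume that the lifts $s_\epsilon(H)$ at $v$ centralise it. They then differ by homomorphisms $H\to F_v$, which are trivial by Lemma~\ref{FA}. We let $s_v$ be this common lift.
\end{proof}

Let $F_n=D*F(Y)$ with $D$ of rank between $2$ and $n-3$, and let $P(D)$ be the set of twistors of $\phi\rho_e\colon D\vto\Out(F)$. By Lemmata~\ref{twistors} and~\ref{twisting tree}, $F$ acts on $P(D)$ by conjugation freely and with finitely many orbits.

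\begin{lem}\label{independent}
The set $P(D)$ depends neither on $Y$ nor on $e$, and is invariant under precomposition with $\ad_t$ for $t\in D$. If $B$ is a free factor of $D$ of rank at least two, then restriction $P(D)\to P(B)$ is a bijection.
\end{lem}
\begin{proof}
For $u\colon D\to\Aut(F_n)$ and $g\in\Aut(F_n)$, let $P_g(u)$ be the set of $F$-orbits of twistors of $\phi\circ\ad_g\circ u$. Its cardinality depends only on $H_0g$, and $\sum_{H_0g}|P_g(u)|$ is unchanged when $u$ is conjugated. Let $e'\neq e^{\pm1}$. The tree of Lemma~\ref{twisting tree} is also a twisting tree for the diagonal of two factors of $D^4$. So
\[ P_g(\rho_e\rho_{e'})=P_g(\rho_e)\cup P_g(\rho_{e'}) \]
for all $g$, and these sets are finite. By \eqref{poison} and counting, $P_g(\rho_{e'})\subseteq P_g(\rho_e)$. By symmetry, $P(D)$ does not depend on $e$.

Any two choices of $Y$ are related by inversions and moves $y\mapsto yz$ with $z\in D\cup(Y\sm\{y\})$; see for instance~\cite{W2}. As $|Y|\geqslant3$, each move leaves some $\rho_e$ unchanged. So $P(D)$ does not depend on $Y$. Since $\rho_e\circ\ad_t$ is the twisting map obtained by replacing $e$ with $et$, invariance under $\ad_t$ follows. The last statement follows from Lemma~\ref{twisting tree} and Proposition~\ref{germs}.
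\end{proof}

For a virtual homomorphism $\kappa$ to $F$ we abbreviate $\ad_g\circ\kappa\circ\ad_t$ to $g\kappa t$.

\begin{lem}\label{gluing}
There is a set $P$ of virtual homomorphisms $F_n\vto F$, invariant under the left action of $F$ and the right action of $F_n$, such that restriction $P\to P(D)$ is a bijection for every free factor $D$ of rank $2$ or $3$. If $\gamma\in\Aut(F_n)$ and $\alpha\in\Aut(F)$ satisfy $\phi\circ\ad_\gamma=\ad_{[\alpha]}\circ\phi$, then $\alpha\circ P\circ\gamma^{-1}=P$.
\end{lem}
\begin{proof}
Given an ordered basis $X=(x_1,\dots,x_n)$, let $P_X=P(\langle x_1,x_2\rangle)$. Let $x_j$ act on $P_X$ on the right through the bijection with $P(\langle x_1,x_2,x_j\rangle)$. This defines an action of $F_n$ commuting with that of $F$.

The isomorphism type of $P_X$, with its two actions, does not depend on $X$. Indeed, nothing changes if we invert an element, exchange $x_1$ and $x_2$, or permute $x_3,\dots,x_n$. Nothing changes if we replace $x_3$ by $x_3x_4$, as we see in $P(\langle x_1,\dots,x_4\rangle)$. If we exchange $x_2$ and $x_3$, we identify the two sets through $P(\langle x_1,x_2,x_3\rangle)$; this commutes with $x_j$, as we see in $P(\langle x_1,x_2,x_3,x_j\rangle)$. These moves connect all bases. Here we have used that $4\leqslant n-3$.

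For $p\in P_X$, the equation $pt=\kappa_p(t)p$ defines a homomorphism $\kappa_p$ on the stabiliser of the orbit $Fp$, which has finite index in $F_n$. We have $\kappa_{gpt}=g\kappa_pt$. Moreover, $\kappa_p$ restricts to $p$ and to the corresponding element of $P(\langle x_1,x_2,x_3\rangle)$. The set $P=\{\kappa_p\}$ depends only on the isomorphism type of $P_X$. So it is canonically associated to $\phi$, and all claims follow.
\end{proof}

Let $X$ be a basis of $F_n$, and let $\mathcal Y$ be the Schreier graph of the $F_n$-set $P$, with edges labelled by $X$. As $P/F$ is finite, each $\kappa\in P$ is equivariant: there is a unique lift $\alpha_\kappa$ of $\phi$ with $\alpha_\kappa(\gamma)\circ\kappa=\kappa\circ\gamma$. A direct computation gives
\begin{equation}\label{change}
\alpha_{\kappa t}(\gamma)=\ad_{\kappa(t\gamma(t)^{-1})}\,\alpha_\kappa(\gamma)
\end{equation}

Assume that $P\neq\emptyset$. For $e\in X^{\pm1}$, let $B$ be generated by two elements of $X\sm\{e^{\pm1}\}$, and let $T_e=\mathbb T(\phi\rho_e|_B)$. This is a tree with edge set $P$. Put $\pi_e(\kappa)=\alpha_\kappa\rho_e|_B$. By \eqref{change}, the edge $\kappa$ runs from $\pi_e(\kappa)$ to $\pi_e(\kappa e^{-1})$, and $\pi_e(\kappa x)=\pi_e(\kappa)$ for $x\in X\sm\{e^{\pm1}\}$. So we have a map
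\[ \pi_e\colon\mathcal Y\to T_e \]
which is bijective on the edges labelled by $e^{\pm1}$ and collapses all others. It does not depend on $B$. Indeed, the same construction works for three elements of $X\sm\{e^{\pm1}\}$, and restriction from three elements to two is a map of trees which is bijective on edges, hence an isomorphism.

Each edge of $T_e$ divides $P$ into two parts. We call such a partition an \emph{$e$-wall}.

\begin{lem}\label{walls}
There is a tree $\mathcal T$ whose edges are the walls, and a map $\mathcal Y\to\mathcal T$ sending each edge to a path of length one or two and covering each edge of $\mathcal T$ exactly once. In particular $F_n$ acts freely on $P$, and each component of $\mathcal Y$ embeds into $\mathcal T$.
\end{lem}
\begin{proof}
Given $e\neq e'$, choose $B$ suitable for both, and let $u=(\rho_e,\rho_{e'})$ on $B\times B$. By Lemmata~\ref{twistors} and~\ref{twisting tree}, $\mathbb T(\phi u)$ is a tree whose edge set consists of two copies of $P$. Each $\kappa\in P$ gives a vertex $\alpha_\kappa u$ of it. Restricting lifts to the first factor collapses the second copy of $P$ and yields $T_e$, and similarly for $e'$. So all $e$-walls and $e'$-walls come from edges of one tree, and no two of them cross.

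Thus the walls are pairwise non-crossing, and finitely many separate any two points of $P$. Let $\mathcal T$ be the dual tree~\cite{Du}. Each wall separates the endpoints of exactly one edge of $\mathcal Y$. The endpoints of an edge labelled by $x$ are separated by one $x$-wall and one $x^{-1}$-wall, which may coincide, and by no others. This gives the required map. The last sentence holds because a closed path in a tree cannot cross an edge exactly once.
\end{proof}

\begin{thm}\label{virtually free}
Let $n\geqslant7$, let $V$ be a finitely generated free product of finite groups and a free group, and let $\psi\colon\Aut(F_n)\vto\Out(V)$. Exactly one of the following holds.
\begin{enumerate}
\item[(a)] For every twisting map $\rho$ on a free factor of rank at most $n-3$, the image of $\psi\rho$ is finite.
\item[(b)] There is an equivariant isomorphism from a finite index subgroup of $F_n$ onto a free factor of $V$.
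\end{enumerate}
Case (b) holds if and only if $H_1(V;\Q)$ involves $\Q^n$. If it holds and $\psi$ factors through $\Out(F_n)$, then $V$ is free and $\psi$ is induced by a cover.
\end{thm}
\begin{proof}
In case (b) the module $H_1(V;\Q)$ involves $\Q^n$, and in case (a) it cannot. If $V$ is virtually cyclic then $\Out(V)$ is finite. Otherwise choose a characteristic free subgroup $F$ of finite index. Non-abelian subgroups of $F$ have trivial centraliser in $V$.

Consider the group of pairs $(\gamma,\alpha)$, where $\alpha\in\Aut(V)$ represents $\psi(\gamma)$, modulo $F$. (If $\psi$ factors through $\Out(F_n)$ we take $\gamma\in\Out(F_n)$.) It is an extension of the domain of $\psi$ by $V/F$, and it maps to $\Out(F)$ injectively on $V/F$. As $\Out(F)$ is virtually torsion free, some finite index subgroup meets $V/F$ trivially and centralises it. This gives $\phi\colon\Aut(F_n)\vto\Out(F)$, whose image commutes with that of $V$.

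If $P=\emptyset$ then every $P(D)$ is empty, and (a) holds by Lemma~\ref{twistors}. Suppose that $P\neq\emptyset$. By Lemma~\ref{gluing}, $V$ acts on $P$ by conjugation. This action is free, commutes with that of $F_n$, and permutes the walls.

Let $Y$ be the component of $\mathcal Y$ containing some $\kappa$. The equation $\kappa t=g\kappa$ extends $\kappa$ to an isomorphism $t\mapsto g$ from a finite index subgroup of $F_n$ onto the stabiliser $V_Y$ of $Y$. The group $V_Y$ acts freely on $Y$, and hence on its image in $\mathcal T$. Replace the image of each component by the cone over its vertex set. This turns $\mathcal T$ into a $V$-tree with trivial edge stabilisers in which $V_Y$ is a vertex stabiliser. So $V_Y$ is a free factor, and (b) holds.

\smallskip
Now let $\psi$ factor through $\Out(F_n)$. We show that $\mathcal Y$ is connected, so that $V_Y=V$; by uniqueness of roots $\psi$ is then induced by a cover. If not, the images of two components $Y,Y'$ meet in a vertex $p$ of $\mathcal T$, and only there. The point $p$ lies on a closed edge of $Y$, say with label $x$ and endpoint $\kappa$.

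Let $e\neq x^{\pm1}$. No $e$-wall separates $\kappa$ from $p$. There is also a vertex $\kappa'$ of $Y'$ which no $e$-wall separates from $p$: if $p$ is the midpoint of an edge of $Y'$, then at most one of the two halves is an $e$-wall. Hence $\pi_e(\kappa)=\pi_e(\kappa')$. Choosing $B\ni x$, we obtain
\[ \alpha_\kappa(\rho_e(b))=\alpha_{\kappa'}(\rho_e(b)) \]
for a non-trivial power $b$ of $x$, which we may take to be the same for all $e$. So the permutation
\[ \lambda\mapsto\alpha_\kappa(\rho_e(b))\circ\lambda\circ\rho_e(b)^{-1} \]
of $P$ fixes $\kappa'$. It permutes the $F_n$-orbits, and so preserves the vertex set of $Y'$.

Since $\phi(\ad_b)=1$, we have $\alpha_\kappa(\ad_b)=\ad_{\kappa(b)}$. By \eqref{inner}, the product of these permutations over all $e\neq x^{\pm1}$ is therefore $\lambda\mapsto\kappa(b)^{-1}\lambda b$. Thus the non-trivial element $\kappa(b)$ of $V_Y$ preserves $Y'$ too, and so fixes $p$. This contradicts the freeness of the action of $V_Y$.
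\end{proof}

\section{Actions on free products}\label{sec products}

In this section
\[ G=G_1*\dots*G_k*F_r \]
is a RAAG with disconnected defining graph, where the $G_i$ correspond to the components with at least two vertices, and $k\geqslant1$. The $G_i$ are one-ended, and so fix a vertex in every free splitting. All outer automorphisms below preserve the conjugacy class of each $G_i$.

A \emph{filling} of $G$ is the quotient $V$ obtained by killing a characteristic finite index subgroup of each $G_i$. Any finite subset of $G\sm\{1\}$ survives in all sufficiently deep fillings. A free splitting of $G$ descends to one of $V$, and two distinct adjacent edges remain distinct when $V$ is deep enough.

We need two results about a free product $G'$ with a free factor system $\mathcal F$ which is \emph{non-sporadic}; see~\cite{GH1} for the terminology.
\begin{itemize}
\item A finitely generated subgroup of $\Out(G',\mathcal F)$ either contains a fully irreducible element, or virtually preserves the conjugacy class of a proper $(G',\mathcal F)$-free factor (Guirardel--Horbez \cite[Theorem 1]{GH1}).
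\item A fully irreducible $[\alpha]$ has a \emph{train track map}~\cite{FM,Ly}. This is an $\alpha$-equivariant self-map $\tau$ of a free splitting whose non-trivial vertex groups form $\mathcal F$. It takes edges to edge paths, every $\tau^j$ is injective on every edge, and the lengths of the images of each edge tend to infinity.
\end{itemize}

\begin{lem}\label{grushko}
Let $\Delta\leqslant\Out(G)$ be finitely generated, with finite image in $\Out(V)$ for every filling $V$. Then $\Delta$ virtually preserves a free splitting of $G$ in which each vertex group is trivial, cyclic, or conjugate to some $G_i$.
\end{lem}
\begin{proof}
Choose a virtually invariant free splitting $S$ whose system of vertex groups is minimal, and suppose that $G'=G_v$ is not of the stated form. We freely replace $\Delta$ by finite index subgroups. Let $\mathcal F$ be maximal among the virtually $\Delta$-invariant proper free factor systems of $G'$ containing the conjugates of the $G_i$ which lie in $G'$.

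We claim that $\mathcal F$ is sporadic. Otherwise some $\delta\in\Delta$ is fully irreducible relative to $\mathcal F$; let $\tau$ and $\alpha$ be as above. A \emph{turn} is a pair of edges issuing from one vertex. The turns crossed by the paths $\tau^j(\epsilon)$ are translates of iterated images of finitely many turns, and none of them is degenerate. A turn of the form $(\epsilon,g\epsilon)$ is mapped to one of the form $(\epsilon',\alpha(g)\epsilon')$. For each of our finitely many turns which ever takes this form, record the element $g\neq1$ at the first time it does.

Kill characteristic finite index subgroups of the groups in $\mathcal F$, chosen so that the recorded elements survive, and call the quotient $V'$. In the quotient tree none of the above turns degenerates, so $\tau$ descends to a train track map. A long path $\tau^j(\epsilon)$ contains an oriented edge and a translate of it by some $h\neq1$, and the translation lengths of $\alpha^j(h)$ are then unbounded. So $\delta$ has infinite order in $\Out(V')$. But for a deep filling $V$, the group $V'$ is an equivariant quotient of the image of $G'$ in $V$, which is a free factor of $V$. This contradicts the hypothesis and proves the claim.

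The sporadic system $\mathcal F$ determines a $\Delta$-invariant one-edge free splitting $S_v$ of $G'$. Let $\epsilon$ be an edge of $S$ at $v$, and suppose that some $s_\epsilon(\delta)$ is hyperbolic on $S_v$. Its axis has finitely many turns up to translation by $s_\epsilon(\delta)$, so $s_\epsilon(\delta)$ remains hyperbolic in a deep filling $V$. It therefore has infinite order in $\Aut(V)$. However, some power of it is inner on $V$ and fixes the image of $\epsilon$, and so is trivial. Hence every element of the finitely generated group $s_\epsilon(\Delta)$ is elliptic, and the group fixes a point of $S_v$. We can now blow up $v$, contradicting the choice of $S$.
\end{proof}

\begin{prop}\label{free products}
Let $n\geqslant7$ and $\phi\colon\Aut(F_n)\vto\Out(G)$. Suppose that the induced action on each $G_i$ is inessential, and that the quotient module $H_1(F_r;\Q)$ does not involve $\Q^n$. Then $\phi$ is inessential.
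\end{prop}
\begin{proof}
Take a twisting map on a free factor $B$ of rank two, and extend it to a twisting map $\rho$ on $A=B*\langle a\rangle$. Every filling $V$ has $H_1(V;\Q)=H_1(F_r;\Q)$, so case (a) of Theorem~\ref{virtually free} holds for $V$. Let $S$ be the splitting given by Lemma~\ref{grushko} for the image of $\phi\rho$. Choose a characteristic finite index subgroup $A'\leqslant A$ on which all the lifts $s_\epsilon$ are defined, and which acts trivially on the cyclic vertex groups.

Let $N$ be the largest normal subgroup of $A$ contained in the kernel of $A'\to\prod\Out(G_i)$. It is an intersection of finitely many conjugates of this kernel, so by hypothesis $B/(B\cap N)$ satisfies a law. For an edge $\epsilon$ at the vertex $v$ fixed by $G_i$, restricting $s_\epsilon$ gives
\[ f_\epsilon\colon N\to\Inn(G_i) \]
It suffices to show that each $f_\epsilon(B\cap N)$ satisfies a law. Indeed, there are finitely many $f_\epsilon$ up to conjugacy. On their common kernel, the lifts of adjacent edges differ by homomorphisms to centres of vertex groups. On the commutator subgroup of this kernel the lifts therefore all agree, fix $S$ pointwise, and are trivial.

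\medskip\noindent\textbf{Step 1:} $f_\epsilon$ is equivariant.

Let $S'$ be another virtually invariant free splitting with a vertex $v'$ whose stabiliser is $G_i$, and let $\epsilon'$ be an edge at $v'$. We claim that $s_{\epsilon'}$ is the lift of an edge of $S$ at $v$. Blow up the cyclic vertices of $S$ to lines, and map the resulting tree $G$-equivariantly to $S'$. Only finitely many edges have images crossing $\epsilon'$. So the conjugates of $G_i$ which fix a vertex beyond $\epsilon'$ lie in a finite non-empty set of directions of $S$ at $v$. The lift $s_{\epsilon'}$ permutes these directions, and so virtually fixes one of them, as claimed.

Hence a finite index subgroup of $\Aut(A)$ permutes the finitely many $G_i$-conjugacy classes of lifts of edges at $v$. Fix $f=f_\epsilon$. We obtain a finite index normal subgroup $H$ of $\Aut(A)$, preserving $N$, such that for $\gamma\in H$ we have
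\[ f(\gamma w)=\alpha f(w)\alpha^{-1} \]
where $\alpha\in\Aut(G_i)$ represents the outer action of $\gamma$. A priori this holds for $w$ in a finite index subgroup of $N$. Since roots are unique in $\Inn(G_i)$, it holds for all $w\in N$.

\medskip\noindent\textbf{Step 2:} $f(B\cap N)$ satisfies a law.

Consider the twisting map $\rho_a\colon B\to\Aut(A)\leqslant\Aut(F_n)$. Let $B_0$ consist of those $b\in B\cap N$ for which $\rho_a(b)$ lies in $H$ and has trivial image in $\Out(G_i)$. By hypothesis, $B_0$ contains a normal subgroup of $B$ whose quotient satisfies a law. Let $\widetilde B$ be the group of pairs $(b,c)\in B_0\times\Inn(G_i)$ such that
\[ f(\rho_a(b)w)=cf(w)c^{-1}\quad\text{for all }w\in N \]
By Step 1 it maps onto $B_0$. On $\widetilde B$ define
\[ f_j(b,c)=f(a^jba^{-j}),\qquad c_0(b,c)=c,\qquad c_j=f_j^{-1}c_{j-1} \]
Since $(ab)^j=(aba^{-1})\cdots(a^jba^{-j})a^j$, we have
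\[ c_j(b,c)\,f(w)\,c_j(b,c)^{-1}=f\big(\ad_{a^j}\rho_a(b)\ad_{a^{-j}}(w)\big) \]
The automorphism on the right fixes $a^jBa^{-j}$ pointwise. So the values of $c_j$ commute with those of $f_j$, and by induction each $c_j$ is a homomorphism.

The group $\Inn(G_i)$ is linear, so by Lemma~\ref{index} all but finitely many $f_j$ have virtually solvable image. For the infinitely many $j$ with $\ad_{a^j}\in H$, the image of $f_j$ is isomorphic to $f(B_0)$ by Step 1. So $f(B_0)$ is virtually solvable, and $f(B\cap N)$ satisfies a law.
\end{proof}

\section{The main results}

\begin{prop}\label{class}
Let $n\geqslant7$, and let $\phi\colon\Aut(F_n)\vto\Out(A_\Gamma)$ be essential. Then $\Gamma$ has a discrete equivalence class $[v]$ such that $\Q^{[v]}$ involves $\Q^n$. In particular, $\Gamma$ has $n$ vertices with equal links.
\end{prop}
\begin{proof}
Call a subgraph \emph{active} if it has the form $\Sigma\sm\Sigma'$, where $\Q^{\Sigma'}\leqslant\Q^\Sigma$ are virtually invariant under $\Aut(F_n)$ and the quotient involves $\Q^n$. We show by induction on $|\Gamma|$ that there is a discrete active subgraph.

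We may assume that the image of $\phi$ lies in $\Out^0(A_\Gamma)$. By induction we may also assume that, for every proper non-empty invariant $\Sigma$, the actions on $A_\Sigma$ and $A_{\Gamma\sm\Sigma}$ are inessential.

\medskip\noindent\textbf{Case 1:} $\Gamma$ is disconnected.

The isolated vertices form an active subgraph, by Theorem~\ref{virtually free} if $\Gamma$ is discrete, and by Proposition~\ref{free products} otherwise.

\medskip\noindent\textbf{Case 2:} $\Gamma$ is connected.

We show that this cannot occur. Since $\phi$ is essential, one of the graphs $J_v$ of Lemma~\ref{raag facts}(2) must be $\Gamma$. If $\Gamma=[v]$ then $\Gamma$ is complete, contradicting Corollary~\ref{linear}. Otherwise $A_\Gamma=A_{[v]}\times A_{\lk([v])}$, and the actions on the subgroup $A_{[v]}$ and on the quotient $A_{\lk([v])}$ are inessential. The outer automorphisms acting trivially on both come from homomorphisms of $A_{\lk([v])}$ to the centre of $A_{[v]}$, and so form an abelian group. Thus $\phi$ is inessential, a contradiction.

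\medskip
Now let $\Delta$ be discrete and active. The filtration of Lemma~\ref{raag facts}(3) induces one on $\Q^\Delta$, with quotients $\Q^{\Delta\cap[v]}$. One of these involves $\Q^n$, and it is a subquotient of $\Q^{[v]}$. This class $[v]$ contains $n$ pairwise non-adjacent vertices, and so is discrete.
\end{proof}

Let $\Gamma^+$ be the disjoint union of $\Gamma$ and an edge. Extending automorphisms by the identity embeds $\Aut(A_\Gamma)$ into $\Out(A_\Gamma*\Z^2)=\Out(A_{\Gamma^+})$.

\begin{thm}\label{main aut}
For $n\geqslant7$ the following are equivalent.
\begin{enumerate}
\item $\Gamma$ has $n$ vertices with equal links.
\item $\Aut(F_n)$ embeds into $\Aut(A_\Gamma)$.
\item A finite index subgroup of $\Aut(F_n)$ embeds into $\Aut(A_\Gamma)$.
\item There is an essential virtual homomorphism $\Aut(F_n)\vto\Out(A_\Gamma)$.
\end{enumerate}
\end{thm}
\begin{proof}
Assume (1). The $n$ vertices generate a copy of $F_n$, whose automorphisms extend by the identity on the other vertices. This gives (2), and hence (3). As $F_n$ is a retract of $A_\Gamma$, the kernel of the induced map to $\Out(A_\Gamma)$ lies in $\Inn(F_n)$, which gives (4).

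Conversely, (4) implies (1) by Proposition~\ref{class}. If (3) holds, the same proposition gives $n$ vertices of $\Gamma^+$ with equal links, and these must lie in $\Gamma$.
\end{proof}

\begin{thm}\label{main out}
Let $n\geqslant7$, and let $\phi\colon\Out(F_n)\vto\Out(A_\Gamma)$ be essential, for instance injective. Then $\Gamma$ is the join of a discrete graph $\Theta$ and a (possibly empty) graph, and the action on $A_\Theta$ is induced by a cover.

Thus $\Out(F_n)$ virtually embeds into $\Out(A_\Gamma)$ if and only if $\Gamma$ is such a join with $|\Theta|=d(n-1)+1$ for some $d\geqslant1$.
\end{thm}
\begin{proof}
Let $[v]$ be given by Proposition~\ref{class}, and put $L=\lk([v])$. As $[v]$ is not a cone, $L$ is invariant, and we have an action on $A_{\Gamma\sm L}$. Let $\Theta\supseteq[v]$ be the set of isolated vertices of $\Gamma\sm L$. Replace the RAAG of each remaining component of $\Gamma\sm L$ by its first homology mod $2$. We obtain an action on a free product $V$ of $A_\Theta$ and non-trivial finite groups, one for each of these components.

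The module $H_1(V;\Q)=\Q^\Theta$ has $\Q^{[v]}$ as a subquotient, and so involves $\Q^n$. By Theorem~\ref{virtually free} the group $V$ is free, so $\Gamma\sm L=\Theta$, and the action on $A_\Theta$ is induced by a cover.

The subgraph $L\cup\lk(L)$ is invariant. Hence the free factor of $A_\Theta$ generated by $\lk(L)\supseteq[v]$ is virtually invariant up to conjugacy. By Corollary~\ref{no invariant} it has finite index, so $\lk(L)=\Theta$. Thus $\Gamma$ is the join of $\Theta$ and $L$, and $|\Theta|=d(n-1)+1$ by Schreier's formula.

Conversely, for such a join $\Out(A_\Theta)$ embeds into $\Out(A_\Gamma)$, and it contains a finite index subgroup of $\Out(F_n)$ by \cite[Proposition 2.5]{BV2}.
\end{proof}

\section{From one RAAG to another}

\begin{cor}
For $n\geqslant7$, no finite index subgroup of $\Out(F_n)$ embeds into the automorphism group of a RAAG.
\end{cor}
\begin{proof}
For non-empty $\Gamma$, the graph $\Gamma^+$ is disconnected and not discrete. So it is not a join as in Theorem~\ref{main out}.
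\end{proof}

Kielak~\cite{K2} showed, by counting commuting involutions, that an embedding $\Out(A_\Gamma)\to\Out(A_{\Gamma'})$ cannot decrease the number of vertices. Here is an obstruction which survives passing to finite index subgroups.

\begin{cor}
Suppose that a finite index subgroup of $\Out(A_\Gamma)$ embeds into $\Out(A_{\Gamma'})$. If $\Gamma$ has $n\geqslant7$ vertices with equal links, then so does $\Gamma'$. In particular, the largest number of vertices with equal links is a commensurability invariant of $\Out(A_\Gamma)$ once it is at least $7$.
\end{cor}
\begin{proof}
The composition of an essential virtual homomorphism with a virtual embedding is essential. Apply the equivalence of (1) and (4) in Theorem~\ref{main aut} to both graphs.
\end{proof}

\end{document}
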